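# Non-transitive groups on spheres have an invariant of degree twelve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every closed subgroup of $O(n)$ that is not transitive on the unit sphere has an invariant polynomial of degree 12 that is non-constant on the sphere. Degree 8 suffices unless $n\in\{4,12,24\}$. Both bounds are sharp. This proves Bannai's 1984 conjecture that orbits of finite groups are spherical designs of bounded strength. It also gives the optimal constant in the diameter gap theorem for quotients of spheres.

## 1. Introduction

Larsen's conjecture expresses a general expectation: invariants of small degree should decide whether a compact linear group is large, whatever the dimension. Guralnick and Tiep proved it for tensor invariants of degree 8 [GT1]. They later classified the complex linear groups that are irreducible on $\mathrm{Sym}^k$ for some $k\ge4$, answering a question of Kollár and Larsen [GT2].

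The question with the weakest hypothesis concerns polynomial invariants of one real vector. A finite set $Y\subset\mathbb S^{n-1}$ is a *spherical $t$-design* if every polynomial of degree at most $t$ has the same average on $Y$ as on the sphere. Bannai conjectured that, for $n\ge3$, an orbit of a finite subgroup of $O(n)$ is a $t$-design only for $t$ below an absolute constant [Ba, HP]. Equivalently, every such group should have an invariant of bounded degree that is non-constant on the sphere.

To my knowledge, the previous general bounds all depend on $n$; see for example [CJVXY]. The theorems of [GT1, GT2] do not apply, because over $\mathbb R$ the absence of invariants is not an irreducibility condition. For instance, $U(d)\subset O(2d)$ is transitive on the sphere but reducible on harmonic quadratic forms.

Call a homogeneous polynomial *non-radial* if it is non-constant on the unit sphere.

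**Theorem.** *Let $n\ge3$, and let $G\le O(n)$ be a closed subgroup that is not transitive on $\mathbb S^{n-1}$.*

*(a) $G$ has a non-radial invariant of degree 12.*

*(b) $G$ has a non-radial invariant of degree 8, unless $n=4$ or $G$ normalizes an irreducible subgroup $E\le O(n)$ with*
$$(n,E)\in\{(12,\,2.J_2),\ (24,\,2.G_2(4)),\ (24,\,6.Suz),\ (24,\,2.Co_1)\}.$$

Thus, for $n\ge3$, a closed subgroup $G$ is transitive if and only if $\dim(\mathrm{Sym}^{12}\mathbb R^n)^G=1$.

Degree 12 is needed in each of the dimensions 4, 12 and 24, as shown by $W(H_4)$, $2.J_2$ and $2.Co_1$ [GS, GT1, HP]. Degree 8 is needed in infinitely many dimensions, as shown by the real Clifford groups [NRS]. The cyclic groups show that $n=2$ must be excluded.

**Corollary 1 (Bannai's conjecture).** *Let $n\ge3$. If a union of $r$ orbits of a finite subgroup of $O(n)$ is a spherical $t$-design, then $t<24r$. If $n\notin\{4,12,24\}$, then $t<16r$.*

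One orbit of $W(H_4)$ is a 19-design [GS]. So the greatest strength of an orbit lies between 19 and 23. We do not determine it.

Gorodski, Lange, Lytchak and Mendes [GLMM], answering a question of Grove, proved that the nonzero diameters of the quotients $\mathbb S^{n-1}/G$, $n\ge3$, are bounded below by a universal constant. They left its value open. The optimal bound was known for $\mathbb S^3$ [DGMS], and for finite groups the diameter tends to $\pi/2$ or more as $n\to\infty$ [Gr].

**Corollary 2 (optimal diameter gap).** *For $G$ as in the Theorem,*
$$\operatorname{diam}(\mathbb S^{n-1}/G)\ \ge\ \tfrac12\arccos\frac{\tan(3\pi/10)}{\sqrt3}\ \approx\ \frac{\pi}{9.63},$$
*and this value is attained. If $n\ne4$, the diameter is at least $\pi/8$.*

The Theorem also strengthens the characteristic zero results quoted above. If $G\le U(d)$ is irreducible on $\mathrm{Sym}^4$, then $U(1)G$ has no non-radial invariant of degree 8. The same holds for a group with the eighth moment of the ambient compact classical group, after adjoining scalars in the unitary case. So (b) reduces both Larsen's conjecture and the $\mathrm{Sym}^4$ problem to real dimension at most 4 and four explicit groups.

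**Method and inputs.** Groups of positive dimension are treated through equations of secant varieties. For finite groups we replace irreducibility by an inequality (Lemma 2) and a divisibility condition (Lemma 6).

The reduction to almost simple groups is of the usual Aschbacher type; compare [GLMM, §3]. Comparing root subgroups with minimal degrees follows [MMT, GT1]. We use the classification of finite simple groups and the published tables in [Atlas, HM, KL, Le]. We do not use the main theorems of [GT1, GT2].

## 2. Two consequences of having no invariants

Let $V=\mathbb R^n$ and $a=n/2$. Write $(x)_k=x(x+1)\cdots(x+k-1)$.

Say that a closed group $G\le O(V)$ *has $R_k$* if it has no non-radial invariant of degree $2k$. This property passes to larger groups and to smaller $k$. If it holds, then every homogeneous polynomial of even degree at most $2k$ has the same average on each $G$-orbit in the sphere as on the whole sphere.

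**Lemma 1.** *Suppose $G$ has $R_4$.*

*(i) A complex-valued homogeneous polynomial of degree at most 4 that vanishes on a nonzero orbit is zero.*

*(ii) Every line in $V$ has at least $\binom{n+3}4$ images under $G$.*

*Proof.* For (i), average the squared modulus of the polynomial. For (ii), a smaller set of lines would lie on a nonzero quartic. ∎

The next lemma is a bound of Delsarte type. The factor $c$ is what makes it strong enough for the Weil representations.

**Lemma 2.** *Suppose $G$ has $R_4$. Let $A\le G$ be a finite abelian subgroup whose action on the real space $V$ is not isotypic. Suppose $A$ has at most $N$ conjugates in $G$, and $c$ of them commute pairwise. Then*
$$n(n+6)\le 8N/c.$$

The action is not isotypic if $A$ is noncyclic, or if $A$ contains a nonscalar involution.

*Proof.* Let $P$ be the projection onto one isotypic component. Write $\operatorname{rank}P=2\alpha$ and $\gamma=a-\alpha>0$. For a uniformly random unit vector $x$, the quantity $y=y(x)=|Px|^2$ satisfies
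$$\mathbb E\,y^i(1-y)^j=(\alpha)_i(\gamma)_j/(a)_{i+j}.$$
Put
$$p(y)=(\gamma)_2\,y^2-2(\alpha+1)(\gamma+1)\,y(1-y)+(\alpha)_2\,(1-y)^2 .$$
The moment formula gives $\mathbb E\,p=\mathbb E\,yp=0$ and $\mathbb E\,y^2p=2(\alpha)_2(\gamma)_2/(a)_4$. The leading coefficient of $p$ is $(a+1)(a+2)$. Hence
$$\mathbb E\,p^2=\frac{2(\alpha)_2(\gamma)_2}{a(a+3)}.$$
The function $p(y(x))^2$ is the restriction of a form of degree 8. So it has this average on every orbit in the sphere.

Choose an orthonormal basis $b_1,\dots,b_n$ diagonalizing all isotypic projections of the $c$ commuting conjugates. For a proportion at least $c/N$ of the elements $g\in G$, the projection $g^{-1}Pg$ is diagonal in this basis. For these $g$, setting $\theta=(\gamma+1)/(\alpha+1)$, we have
$$\frac1n\sum_i p(y(gb_i))^2=\frac{\alpha\,p(1)^2+\gamma\,p(0)^2}{a}=(\alpha)_2(\gamma)_2\,\frac{\gamma\theta+\alpha/\theta}{a}\ \ge\ (\alpha)_2(\gamma)_2 .$$
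The last step holds because $\theta-1$ and $\gamma-\alpha/\theta$ have the same sign. Averaging over $G$ gives $c/N\le2/(a(a+3))$, as claimed. ∎

## 3. Dimension four

**Lemma 3.** *If $G\le O(4)$ has $R_6$, then $G$ is transitive.*

*Proof.* Identify $V$ with $\mathbb H$. The elements of $G\cap SO(4)$ are maps $x\mapsto lx\bar r$ with $l,r\in Sp(1)$. Let $G_l,G_r\le SO(3)$ be the images of the elements $l$ and $r$.

If one of these groups is $SO(3)$, then $G^\circ$ either contains a transitive $Sp(1)$ or is conjugate to the standard $SO(3)$. In the second case $G$ is reducible, contrary to $R_1$.

Suppose both are proper. A proper closed subgroup of $SO(3)$ lies in $O(2)$, the octahedral group or the icosahedral group. Each of these fixes a nonzero vector in the 13-dimensional representation $\tau$ on harmonic sextics. Choose nonzero $u$ fixed by $G_l$ and $w$ fixed by $G_r$. Then $f(x)=(\tau(x)w,u)$ is a nonzero spherical harmonic of degree 12, invariant under $G\cap SO(4)$.

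If $G$ also contains a map $\sigma(x)=s\bar xt$, then $s\bar t\in G_l$ and $sG_r\bar s\subset G_l$. These facts follow by squaring $\sigma$ and by conjugating by $\sigma$. We may therefore take $w=\tau(\bar s)u$. Then $\tau(t)w=u$, and $f\circ\sigma=f$. In either case $f$ contradicts $R_6$. ∎

**In §§4–6, $G$ has $R_4$, and $n\ge3$, $n\ne4$.**

## 4. Reduction to almost simple groups

### Scalars

Call a unital subalgebra of $\mathrm{End}(V)$ *invariant* if it is closed under transposition and normalized by $G$. Every invariant algebra $\mathcal B$ is either a division algebra or irreducible on $V$.

To see this, note first that $G$ permutes no nontrivial orthogonal decomposition $V=\bigoplus V_i$, since $\sum|x_i|^4$ is non-radial. So $\mathcal B$ is simple. Thus $\mathcal B=M_r(\mathbb D)$ acts on $V=M_{r\times s}(\mathbb D)$ for a division algebra $\mathbb D$. The squared norm of the projection to $\mathcal B$ of the operator $(\cdot,x)x$ is a $G$-invariant quartic. It is proportional to $\operatorname{tr}((xx^*)^2)$, which is non-radial if $r,s\ge2$.

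Fix a maximal invariant division algebra $\mathbb K$, of dimension $\beta\in\{1,2,4\}$. Let $Z$ be its group of elements of norm one. We replace $G$ by $ZG$, and call the original group $G_0$. Put
$$\Gamma=G/Z,\qquad C=C_G(\mathbb K).$$
Then $G=ZC$, except that $ZC$ may have index 2 when $\mathbb K=\mathbb C$.

If $\mathbb K=\mathbb R$, let $W=V\otimes\mathbb C$. Otherwise let $W$ be $V$ with the complex structure given by $i\in\mathbb K$. Put $d=\dim_{\mathbb C}W$, so that $n\in\{d,2d\}$.

**Lemma 4.** *If $H\trianglelefteq G$, $H\le C$ and $H\not\le Z$, then the commutant of $H$ in $\mathrm{End}(V)$ is $\mathbb K$. In particular, $H$ is irreducible on $W$.*

*Proof.* The span $\mathbb L$ of $H$ is invariant. If it is irreducible, its commutant is an invariant division algebra containing $\mathbb K$, and so equals $\mathbb K$.

Otherwise $\mathbb L$ is a division algebra. By maximality of $\mathbb K$, the algebra $\mathbb{KL}$ is irreducible. But simple $\mathbb K\otimes\mathbb L$-modules have dimension 1, 2 or 4, a contradiction. ∎

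### Semisimple groups

**Proposition 5.** *Suppose $G$ normalizes a compact connected semisimple group $L\le O(V)$ with commutant $\mathbb K$. Then $L$ has simple Lie algebra and is transitive on the sphere.*

*Proof.* Write $W=W(\lambda)$, where $\lambda$ is the highest weight. Let $X\subset W$ be the closure of the $L_{\mathbb C}$-orbit of a highest weight vector. Every linear or antilinear map normalizing $L$ preserves $X$. By Kostant's theorem [Li],
$$X=\{v: v\otimes v\in W(2\lambda)\}.$$
So $X$ is cut out by the space $I$ of quadrics vanishing on it.

If $I=0$, then $X=W$. In this case the flag variety of $L$ defined by $\lambda$ is $\mathbb P(W)$, so $L$ is simple and transitive.

*Case $\mathbb K=\mathbb C$.* Lemma 1(i) gives $I=0$.

*Case $\mathbb K=\mathbb H$.* For $v\in X$, also $jv\in X$. Hence each $q\in I$ restricts on the plane $\mathbb Kv=\{sv+t\,jv: s,t\in\mathbb C\}$ to a multiple of $st$. For $q_1,q_2\in I$, the quartic
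$$q_1(x)q_2(jx)-q_2(x)q_1(jx)$$
therefore vanishes on the $G$-stable set $\mathbb KX$. By Lemma 1 it is zero. Since $j$ is antilinear, $q_1$ and $q_2$ are proportional. So $\dim I\le1$. The symplectic module $W$ has no invariant quadric, and therefore $I=0$.

*Case $\mathbb K=\mathbb R$.* Call a dominant weight of a semisimple Lie algebra *thin* if some nonzero form of degree at most 4 on its module vanishes on $X+X$. The $G$-stable set $X+X$ contains nonzero real vectors $v+\bar v$. So $\lambda$ is not thin, by Lemma 1. We now list thin weights, using Bourbaki's numbering.

1. **Sums $\lambda'+\lambda''$, where $W(\lambda')$ and $W(\lambda'')$ have dimension at least 3.** In $W(\lambda')\otimes W(\lambda'')$, the elements of $X$ have rank at most one, while a sum of three general elements of $X$ has rank three. Take a $3\times3$ minor.

2. **The weight $\omega_2$ of $A_5$, of $B_r$ and $C_r$ ($r\ge3$), and of $D_r$ ($r\ge4$).** The module is a space of bivectors containing one of rank at least 6, and $X$ consists of decomposable bivectors. Take a $6\times6$ Pfaffian.

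3. **The weight $\omega_4$ of $C_4$.** Let $e_i,f_i$ be a symplectic basis and $\eta_i=e_i\wedge f_i$. Contraction with $e_1^*\wedge f_1^*$ sends $X$ to decomposable bivectors. It sends the primitive 4-vector
$$(\eta_1\eta_2+\eta_3\eta_4)+(\eta_1\eta_3+\eta_2\eta_4)-2(\eta_1\eta_4+\eta_2\eta_3)$$
to a bivector of rank 6. Again take a Pfaffian.

4. **The weights $\omega_1,\omega_6$ of $E_6$ and $\omega_4$ of $F_4$.** Here $X$ consists of elements of rank at most one in the Albert algebra. Take the cubic norm.

5. **The spin weights of $D_7$ and $B_6$.** These have the same cone $X$. The ideal of its secant variety is generated by a nonzero module of quartics [LW, Theorem 1.3].

6. **Any weight whose restriction to a subdiagram $J$ is thin.** Let $W_J$ be the sum of the weight spaces with weights in $\lambda-\mathbb NJ$. It is the irreducible module of highest weight $\lambda$ for the Levi subalgebra. Let $\phi:W\to W_J$ be the weight projection. Then $\phi\otimes\phi$ maps $W(2\lambda)$ onto $W(2\lambda)_J$. By Kostant's theorem, $\phi(X)$ lies in the cone for $J$. Compose the given form with $\phi$.

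Suppose $\lambda$ is not fundamental. Call the fundamental weight of an $A_1$ factor *small*. By item 1, $\lambda$ is a sum of three small weights, or of a small weight and a fundamental weight. Three small weights give a symplectic module. Two small weights give $SO(3)$ on $\mathbb R^3$, since $n\ne4$. In the remaining case $L$ has a unique $A_1$ factor. It spans an invariant copy of $\mathbb H$, contrary to $\mathbb K=\mathbb R$.

Suppose $\lambda$ is fundamental. The table covers all fundamental weights of real type. Parentheses give the subdiagram used in item 6.

| Type | Thin weights | Remaining weights of real type |
|---|---|---|
| $A_r$, $r\equiv3\pmod 4$ | $\omega_{(r+1)/2}$ for $r\ge7$ ($A_5$) | $\omega_2$ of $A_3$ |
| $B_r,D_r$ | those neither natural nor spin ($B_s,D_s$); spin for $r\ge7$ ($B_6,D_7$) | natural; spin for $B_3,B_4,D_4$ |
| $C_r$, $r\ge3$ | $\omega_i$ for $1<i<r$ ($C_s$); $\omega_r$ for $r\ge4$ ($C_4$) | none |
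| $G_2$ | | $\omega_1$, adjoint |
| $F_4$ | $\omega_2$ ($B_3$), $\omega_3$ ($C_3$), $\omega_4$ | adjoint |
| $E_6,E_7,E_8$ | $\omega_1,\omega_6$ ($E_6$); $\omega_3,\omega_5$ ($A_5$); $\omega_4$ ($D_4$); for $E_8$ also $\omega_2$ ($D_7$) and $\omega_7$ ($A_5$) | adjoint for $E_6,E_8$ |

In the adjoint cases $G\le\pm\mathrm{Aut}(\mathfrak l)$. For $G_2,F_4,E_6,E_8$, every automorphism of the root system lies in the Weyl group up to sign. So a basic invariant of degree $6,6,6,8$, respectively, is a non-radial $G$-invariant. This contradicts $R_4$.

What remains are the transitive groups $SO(n)$, $G_2$, $\mathrm{Spin}(7)$ and $\mathrm{Spin}(9)$. ∎

### The reduction

Suppose $C^\circ\not\le Z$. By Lemma 4, the centre of $C^\circ$ lies in $Z$. So Lemma 4 and Proposition 5 apply to $L=[C^\circ,C^\circ]$, which is therefore simple and transitive. Now $\mathfrak l\cap\mathrm{Lie}(G_0)$ is an ideal of $\mathfrak l$ of codimension at most $\beta-1<n-1\le\dim\mathfrak l$. Hence $L\le G_0$, and $G_0$ is transitive.

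From now on we assume that $G_0$ is not transitive. Then $\Gamma$ is finite. Also $ZC/Z\ne1$, since otherwise irreducibility would force $n\in\{1,2,4\}$. Let $M\le ZC/Z$ be a minimal normal subgroup of $\Gamma$, and let $H$ be its preimage in $C$.

Let $u_1,\dots,u_\beta$ be the standard basis of $\mathbb K$, and put
$$h(x,y)=\sum_i(u_ix,y)^2 .$$
For unit vectors, this is the squared length of the projection of $y$ to $\mathbb Kx$. It is symmetric, $G$-invariant and unchanged by replacing $x$ with $zx$ for $z\in Z$.

*Suppose $M$ is abelian.* Then $H$ permutes an orthogonal decomposition of $V$ into $\mathbb K$-lines. For $\mathbb K=\mathbb C$ this holds because $H$ is nilpotent. Otherwise $H$ is an extraspecial 2-group, and the claim is visible in its usual model $(\mathbb R^2)^{\otimes r}$ or $(\mathbb R^2)^{\otimes r}\otimes\mathbb H$.

The invariant
$$\sum_{g\in M}h(gx,x)\bigl(|x|^4-h(gx,x)\bigr)$$
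has degree 8 and vanishes on those lines, so it is zero. Its terms are nonnegative. By connectedness, each $h(gx,x)$ is identically 0 or identically 1 on the sphere. Only $g=1$ fixes all $\mathbb K$-lines. Thus the lines $g\mathbb Kx$, for $g\in M$, are pairwise orthogonal, and $|M|\le d$. But Lemma 4 gives $|M|\ge d^2$, a contradiction.

*So $M$ is nonabelian.* Then $[H,H]$ is a central product of quasisimple groups $E_1,\dots,E_r$, permuted by $G$. Let $K_i$ be the group of isometries in the real span of $E_i$, and put $L_i=[K_i^\circ,K_i^\circ]$.

The group $K_i$ is a product of compact classical groups, so $K_i/L_i$ is solvable. Hence $E_i\le L_i$. The groups $L_i$ commute with each other and with $\mathbb K$, and $G$ permutes them. Proposition 5, applied to their product, gives $r=1$.

We have reached the following situation.

> $G$ has a finite quasisimple normal subgroup $E$ with commutant $\mathbb K$. With $S=E/Z(E)$, we have $S\le\Gamma\le\mathrm{Aut}(S)$.

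The last inclusion holds because an element of $G$ centralizing $S$ centralizes $E$, and therefore lies in $Z$.

### A divisibility condition

The next argument is in the spirit of Venkov's integrality arguments for lattices whose minimal vectors form designs.

**Lemma 6.** *If $G$ has $R_k$ and $\Gamma$ is finite, then*
$$|\Gamma|\cdot\frac{\beta(\beta+2)\cdots(\beta+2k-2)}{n(n+2)\cdots(n+2k-2)}$$
*is $p$-integral for every odd prime $p$.*

*Proof.* Call this number $\kappa$. For fixed $y$, the sum below is a $G$-invariant form of degree $2k$ in $x$. Averaging it over the sphere gives
$$\sum_{g\in\Gamma}h(gx,y)^k=\kappa\,|x|^{2k}|y|^{2k}.$$

There is a finite group $F\le G$ that contains the $u_i$ and maps onto $\Gamma$. For $\mathbb K=\mathbb R$, take $G$. For $\mathbb K=\mathbb H$, take $Q_8C$. For $\mathbb K=\mathbb C$, take the stabilizer of $\{\pm\omega,\pm i\omega\}$, where $0\ne\omega\in\wedge^dW$.

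Extend the $p$-adic valuation to a valuation $v$ of $\mathbb R$. Let $\Lambda$ be the $\mathbb Z$-span of a nonzero $F$-orbit. Choose $w,w'$ in this orbit with $m=v((w,w'))$ minimal. All inner products in $\Lambda$ then have valuation at least $m$.

Since $p$ is odd, some $z\in\{w,w',w+w'\}$ has $v(|z|^2)=m$. Hence $v\bigl(h(gz,z)/|z|^4\bigr)\ge0$ for all $g\in F$. Put $x=y=z$. ∎

Write $\Pi(n)=n(n+2)(n+4)(n+6)$. The case $k=4$ gives:

> **(D)** Every divisor of $\Pi(n)$ that is coprime to 210 divides $|\mathrm{Aut}(S)|$.

## 5. Dimensions at least 25

Assume $n\ge25$. We derive a contradiction for each simple group $S$.

Let $\mathcal E$ consist of the sporadic groups, the groups $A_m$ with $m\le12$, and
$$L_3(2),\ L_3(4),\ U_3(3),\ U_3(5),\ U_4(2),\ U_4(3),\ U_6(2),\ Sp_6(2),\ \Omega_8^+(2),$$
$$\Omega_7(3),\ Sz(8),\ G_2(3),\ G_2(4),\ {}^3D_4(2),\ {}^2F_4(2)',\ F_4(2),\ {}^2E_6(2).$$
This list includes every simple group with an exceptional Schur multiplier.

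### 5.1 Alternating groups

Let $S=A_m$ with $m\ge13$. Let $A\le E$ be generated by the lift of order 3 of a 3-cycle.

Suppose $A$ is not isotypic. Lemma 2 applies with $N=\binom m3$ and $c=\lfloor m/3\rfloor$, and gives $n<2m$. The only nontrivial irreducible projective representation of degree below $2m$ is the natural one, of degree $m-1$. Indeed, the other linear degrees are at least $m(m-3)/4$, and the spin degrees are at least $2^{\lfloor(m-2)/2\rfloor}$; see [GLMM, §4.1]. The natural representation has an orbit of $m$ lines, contrary to Lemma 1(ii).

Suppose $A$ is isotypic. Its generator then has a quadratic minimal polynomial. By Wales [Wa], $W$ is a basic spin module, of degree $2^{\lfloor(m-2)/2\rfloor}$. So $n=2^j$ with $j\ge5$ and $m\le2j+3$.

Apply Lemma 2 to the noncyclic group generated by the lifts of two disjoint 3-cycles. Here $N=\frac12\binom m3\binom{m-3}3$ and $c=\binom{\lfloor m/3\rfloor}2$. We obtain
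$$4^j<2m(m-1)(m-3)(m-4)<2(2j+1)^4,$$
so $j\le8$. For $j=5,6,7,8$, the number $\Pi(2^j)$ is divisible by $19,17,67,43$, respectively. Each of these primes exceeds $2j+3$, contrary to (D).

### 5.2 Groups of Lie type outside $\mathcal E$

Here $E$ is a quotient of the simply connected group. Let $A\le E$ be a long root subgroup. For the Suzuki and Ree groups, take the centre of a Sylow subgroup in the defining characteristic, which is noncyclic.

By [MMT, Corollary 2.10], quoted in [GT1, Proposition 7.1], a long root subgroup has two distinct, non-dual characters on every nontrivial irreducible module. The only exceptions are $SL_2(5)$, $SU_3(3)$ and $Sp_4(3)$. So $A$ is not isotypic.

Automorphisms permute the long root subgroups, except for $Sp_4$ and $F_4$ in characteristic 2 and $G_2$ in characteristic 3. In those cases we double $N$. We use the following commuting families:

- for linear groups, the transvection groups with a given centre;
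- for symplectic and unitary groups, the transvection groups with centre in a given maximal totally isotropic subspace;
- for orthogonal groups, the root subgroups of the totally singular lines through a given singular point;
- for $G_2$, ${}^3D_4$ and ${}^2F_4$, the $q+1$ subgroups on a line of the generalized polygon;
- for $Sz(q)$ and ${}^2G_2(q)$, the group $A$ alone.

The table gives the resulting value of $\nu=N/c$. Its last column follows from the Landazuri–Seitz bounds [LS], [KL, Table 5.3.A].

| $S$ | Upper bound for $\nu$ | Lower bound for $d$ |
|---|---|---|
| $L_m(q)$, $m\ge3$ | $(q^m-1)/(q-1)$ | $q^{m-1}-1$ |
| $PSp_{2m}(q)$, $m\ge1$, except the next row | $q^m+1$ | $(q^m-1)/2$ |
| $Sp_4(q)$, $q\ge4$ even | $2(q^2+1)$ | $q(q-1)^2/2$ |
| $U_m(q)$, $m\ge4$ even | $q^{m-1}+1$ | $(q^m-1)/(q+1)$ |
| $P\Omega^\epsilon_m(q)$, $m\ge7$ | $\frac32q^{m-3}$ | $\frac34q^{m-3}$ |
| $G_2(q)$, $q\ge5$ | $2(q^4+q^2+1)$ | $q(q^2-1)$ |
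| ${}^3D_4(q)$, $q\ge3$ | $q^8+q^4+1$ | $q^3(q^2-1)$ |
| $Sz(q)$, $q\ge32$ | $q^2+1$ | $(q-1)\sqrt{q/2}$ |
| ${}^2G_2(q)$, $q\ge27$ | $q^3+1$ | $q(q-1)$ |
| ${}^2F_4(q)$, $q\ge8$ | $(q^3+1)(q^6+1)$ | $q^4(q-1)\sqrt{q/2}$ |
| $U_m(q)$, $m$ odd | $q^m+1$ | $(q^m-q)/(q+1)$ |

In the orthogonal row, $\nu$ is the number of singular points divided by $q+1$.

In the first five rows $\nu\le3d\le3n$, so Lemma 2 gives $n\le18$. In the next five rows $8\nu<d^2$, contrary to Lemma 2, except for ${}^3D_4(3)$.

In the last row $\nu\le(q+1)(n+1)$, so Lemma 2 gives $n\le8q+3$. Since $n\ge25$, this forces $m=3$ and $q\le9$. Then $n(n+6)\le8(q^3+1)$ and $S\notin\mathcal E$ leave $q\in\{7,8,9\}$.

The four surviving groups all contradict (D):

| $S$ | Range for $n$ | Primes not dividing $\lvert\mathrm{Aut}(S)\rvert$, one of which divides $\Pi(n)$ |
|---|---|---|
| $U_3(7)$ | 42–49 | 13, 23, 47, 53 |
| $U_3(8)$ | 56–61 | 31, 61 |
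| $U_3(9)$ | 72–73 | 37, 79 |
| ${}^3D_4(3)$ | 216–227 | 109, 113, 223, 227 |

It remains to treat $F_4$, $E_6^\epsilon$, $E_7$ and $E_8$. Put $e=8,11,17,29$, respectively. The Landazuri–Seitz bounds give $d\ge\frac34q^e$. Writing $[r]=(q^r-1)/(q-1)$, the numbers of long root subgroups are
$$(q^4+1)[12],\qquad (q^4+1)(q^6+\epsilon q^3+1)[12],$$
$$(q^8+q^4+1)(q^{12}+q^6+1)[14],\qquad (q^6+1)(q^{10}+1)(q^{12}+1)[30].$$
So $N\le3q^{2e-1}$, even after doubling for $F_4(2^f)$ with $f\ge2$. Each group has a long root subsystem subgroup $D_4(q)$, which supplies $c\ge35$. Thus
$$8N/c\le\tfrac{12}{35}q^{2e}<d^2,$$
contrary to Lemma 2.

### 5.3 The groups in $\mathcal E$

We first bound $n$ according to its parity. Group orders, class sizes and characters are taken from [Atlas].

*Even $n$.* Lehmer's tables [Le] give the following bounds. If $a(a+1)(a+2)(a+3)$ has no prime factor above 29, then $a\le322$. If it has none above 31, then $a\le1518$. By (D), $n\le644$ or $n\le3036$ when $|\mathrm{Aut}(S)|$ satisfies the corresponding condition.

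Inspection of the integers up to 325 shows that, if no prime factor exceeds 23 and $a\ge13$, then
$$a\in\{13,\dots,25,\ 32,33,48,49,54,63,75,168,207,322\}.\tag{1}$$

*Odd $n$.* Then $\mathbb K=\mathbb R$ and $E=S$. Let $\rho$ be the largest divisor of $|\mathrm{Aut}(S)|$ coprime to 30. Among $n,n+2,n+4,n+6$, discard any multiple of 5 and a term of largest 3-adic valuation. At least two terms remain. By Lemma 6, the product of two of them divides $21\rho$. So
$$n^2<21\rho.\tag{2}$$

**The smaller groups.** Consider the members of $\mathcal E$ other than the thirteen groups in the last table of this section. They have $\rho\le1771$, and their orders are divisible neither by $11^2$ nor by a prime above 23.

If $n$ is odd, then $n\le192$ by (2). One of $n,n+2,n+4,n+6$ is a prime above 23, unless $n\in\{115,117,119,141,183\}$. In those cases $\Pi(n)$ is divisible by $11^2$, 47 or 61. Each possibility contradicts (D).

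If $n$ is even, (1) and (D) leave these values.

| Primes above 7 lie in | $S$ | Possible $n$ |
|---|---|---|
| $\{11,13\}$ | $Sz(8)$, $G_2(3)$, $G_2(4)$, $\Omega_7(3)$, ${}^3D_4(2)$, ${}^2F_4(2)'$, $Suz$, $Fi_{22}$ | 26, 48, 50, 126 |
| $\{11,19\}$ | $J_1$, $HN$ | 36, 38, 108 |
| $\{17,19\}$ | $J_3$ | 28, 30, 32, 34, 36, 96 |
| $\{11,23\}$ | $M_{23}$, $M_{24}$, $Co_2$, $Co_3$ | 40, 42, 44 |
| $\{11\}$ | all the others | none |

Only two of these are dimensions of irreducible real representations of a cover of $S$.

The first is $3.J_3$, with $n=36$ and $\beta=2$. Lemma 6 would make $|\mathrm{Aut}(J_3)|$ divisible by 7, which is false.

The second is ${}^3D_4(2)$, with $n=26$. This representation occurs in the permutation character of degree 819. So some line has at most $3\cdot819<\binom{29}4$ images, contrary to Lemma 1(ii).

**The larger groups.** For the first nine groups in the next table we use Lehmer's bounds and (2).

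For $Ly$, $J_4$, $B$ and $M$ we apply Lemma 2 to the preimage in $E$ of a subgroup generated by a $2A$-involution. In $2.B$ this preimage is a four-group. The class sizes are
$$1296826875,\quad 3980549947,\quad 13571955000,\quad 97239461142009186000.$$
We take $c=1$ for the first three groups, and $c=3$ for the Monster.

The table lists every irreducible real dimension $n\ge25$ allowed by the bounds. For each, it gives a divisor of $\Pi(n)$ coprime to $210\,|\mathrm{Aut}(S)|$.

| $S$ | Bound on $n$ (even; odd) | $n$ | Divisors |
|---|---|---|---|
| $He$ | 644; 350 | 102, 306 | 53, 31 |
| $F_4(2)$ | 644; 480 | 52 | 29 |
| ${}^2E_6(2)$ | 644; 6900 | none | |
| $Co_1$ | 644; 1840 | 276, 299, 1771 | 139, 43, 197 |
| $Fi_{23}$ | 644; 2870 | none | |
| $Ru$ | 644; 240 | 56, 406 | 31, 17 |
| $Fi_{24}'$ | 644; 108100 | 8671, 57477 | 59, 229 |
| $O'N$ | 3036; 6840 | 684, 990 | 43, 71 |
| $Th$ | 3036; 2810 | 248 | 127 |
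| $Ly$ | 102000 | 4960, 45694, 48174 | 827, 17, 3011 |
| $J_4$ | 179000 | 2666 | 89 |
| $B$ | 330000 | 4371, 96255, 96256 | 4373, 2917, 61 |
| $M$ | $1.7\cdot10^{10}$ | 196883, 21296876, 842609326 | 233, 2689, 1595851 |

Every entry contradicts (D). Hence $n\le24$.

## 6. Dimensions at most 24

We use the list of irreducible representations of quasisimple groups of small degree, with their indicators, in [HM].

If $n$ is odd, Lemma 6 with $k\le4$ shows that each prime among $n,n+2,n+4,n+6$ divides $|\mathrm{Aut}(S)|$. No real representation of odd degree $3\le n\le23$ in the list satisfies this.

If $n$ is even, Lemma 6 with $k\le4$ shows that $|\mathrm{Aut}(S)|$ is divisible by the following number.

| $n$ | 6 | 8 | 10 | 12, 14 | 16, 18 | 20, 22 | 24 |
|---|---|---|---|---|---|---|---|
| $\mathbb K=\mathbb R$ | 1 | 5 | 35 | 7 | 11 | 143 | 91 |
| $\mathbb K\ne\mathbb R$ | 5 | 35 | 35 | 7 | 11 | 143 | 91 |

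The natural representations of the alternating groups are excluded by Lemma 1(ii). The list then leaves these groups $E$.

| $n$ | $\mathbb K=\mathbb R$ | $\mathbb K=\mathbb C$ | $\mathbb K=\mathbb H$ |
|---|---|---|---|
| 6 | $L_2(7)$, $U_4(2)$ | $3.A_6$ | |
| 8 | $A_6$, $2.A_8$, $2.A_9$, $2.Sp_6(2)$, $2.\Omega_8^+(2)$ | $2.A_7$ | |
| 12 | $L_2(13)$ | $3.A_7$, $6.A_7$, $6.L_3(4)$, $6_1.U_4(3)$ | $2.L_2(7)$, $2.L_2(13)$, $U_3(3)$, $2.J_2$ |
| 14 | $A_7$, $A_8$, $L_2(13)$, $U_3(3)$, $G_2(3)$, $J_2$ | $U_3(3)$ | |
| 24 | $2.Co_1$ | $6.Suz$ | $2.L_2(13)$, $2.G_2(4)$ |

**Cases excluded by Lemma 2.** In each of the following cases, $8N/c<n(n+6)$.

- For $S=L_2(7)$ or $L_2(13)$, root subgroups give $8N/c=64$ or $112$.
- For $U_3(3)$, the 63 involutions, with $c=3$, give $168$.
- For $E=A_6$, the ten Sylow 3-subgroups give $80$.
- For $E=A_7$ or $A_8$, the 3-cycles, with $c=2$, give $140$ or $224$.

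**Cases excluded by Lemma 1(ii).** In the following cases $[\Gamma:S]\le2$. For $\Omega_8^+(2)$ this holds because triality does not lift to the double cover.

- $U_4(2)$ permutes the 36 root lines of $E_6$, and $72<\binom94$.
- The four remaining real groups with $n=8$ permute the 120 root lines of $E_8$, and $240<\binom{11}4$.
- In dimension 14, a nonzero vector is fixed by the subgroup $L_3(3)$ of index 756 in $G_2(3)$, and by the subgroup of index 315 in $J_2$. We have $2\cdot756<\binom{17}4$.

**The six remaining complex groups with $n\le12$.** Let $P$ be the orthogonal projection onto a $G$-stable complex subspace of $\mathrm{Sym}^4W$. Then $|Px^4|^2$ is an invariant of degree 8, so it is constant on the sphere. A Hermitian form on $\mathrm{Sym}^4W$ is determined by its values on fourth powers, so $P$ is scalar.

In all six cases $[\Gamma:S]$ is a power of 2. By Clifford theory, the $E$-constituents of $\mathrm{Sym}^4W$ therefore have degree 15 if $d=3$, degree 35 if $d=4$, and degree 63 or 126 if $d=6$. Each case is impossible:

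- The groups $3.A_6$ and $6_1.U_4(3)$ lie in complex reflection groups with an invariant sextic, and $6.L_3(4)\le6_1.U_4(3)$. The second derivatives of the sextic give a constituent of degree at most 6 when $d=3$, and at most 21 when $d=6$.
- Irreducible characters of covers of $A_7$ have degree at most $\sqrt{2520}<63$. This excludes $3.A_7$ and $6.A_7$.
- In $2.A_7$, the lift of order 3 of a 3-cycle has eigenvalues $\zeta_3,\zeta_3,\bar\zeta_3,\bar\zeta_3$ on $W$. Its trace on $\mathrm{Sym}^4W$ is $-4$. The irreducible character of degree 35 takes the value $-1$ there.

Only $2.J_2$, $2.G_2(4)$, $6.Suz$ and $2.Co_1$ remain. This proves part (b) of the Theorem.

For part (a), suppose that a non-transitive group has $R_6$. By Lemma 3, $n\ne4$, so we are in one of these four cases. Apply Lemma 6 with $k=6$. For $n=12$ it shows that 11 divides $|\mathrm{Aut}(J_2)|$. For $n=24$ it shows that 17 divides $|\mathrm{Aut}(S)|$. Both conclusions are false, and the Theorem is proved. ∎

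## 7. Proofs of the corollaries

*Proof of Corollary 1.* Let $f$ be a non-radial real invariant of degree $D$, where $D=12$ or $D=8$ is supplied by the Theorem. Let $c_1,\dots,c_r$ be its values on the $r$ orbits. The polynomial $\prod_i(f-c_i)^2$ has degree $2Dr$ and vanishes on these orbits. Its average on the sphere is positive, because $f$ takes infinitely many values there. Hence $t<2Dr$. ∎

*Proof of Corollary 2.* For $n=4$, the bound is [DGMS, Theorem A]. It is attained by the central product of $U(1)$ with the binary icosahedral group. It remains to prove the bound $\pi/8$ for $n\ne4$.

Suppose $G$ has a non-radial real invariant of degree 8. We use a Bernstein-type inequality, as is done for Grassmannians in [Sym]. Scale the invariant and add a constant to obtain a function $f$ with range $[-1,1]$ on the sphere.

On each great circle, $f$ is a trigonometric polynomial of degree at most 8. The Bernstein–Szegő inequality gives $(f')^2+64f^2\le64$. So $\arccos f$ is 8-Lipschitz. The $G$-stable sets $\{f=1\}$ and $\{f=-1\}$ are therefore at distance at least $\pi/8$.

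Otherwise $G$ normalizes one of the four groups $E$ in part (b). It then preserves a finite union of subspaces of dimension at most 4.

- For $n=12$, take the 315 quaternionic root lines of the reflection group $2.J_2$ [Co].
- For $n=24$, the group $E$ preserves a Leech lattice. Take the $\mathbb K$-lines through its minimal vectors, together with their $G$-images. Since $|\mathrm{Out}(S)|\le2$, there are at most $196560$ of them.

By the beta distribution, the points within distance $\pi/8$ of one such subspace have measure at most $(\frac n2-1)\sin^{n-4}(\pi/8)$. The total measure of these neighbourhoods is less than $0.73$ for $n=12$, and less than $0.01$ for $n=24$. So some point of the sphere lies at distance greater than $\pi/8$ from a nonempty $G$-stable set. ∎
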